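# Atoms meet stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the blowup formula for the quantum Chen–Ruan cohomology of smooth projective Deligne–Mumford stacks. It holds for all weighted blowups, including root stacks, and has a companion for weighted projective bundles. This settles the conjectures on which Cavenaghi, Katzarkov and Kontsevich based their theory of Chen–Ruan atoms.

As applications, we show that every atom of a stack is an atom of a variety, compute the atoms of an orbifold from its coarse space up to codimension two, and classify the orbifold surfaces with semisimple quantum cohomology.

## 1. Introduction

Let $X$ be a smooth complex projective variety and $Z\subset X$ a smooth subvariety of codimension $r$. Iritani [I3] proved that, after a change of variables, the quantum connection of $\mathrm{Bl}_ZX$ is the sum of that of $X$ and $r-1$ copies of that of $Z$. Katzarkov, Kontsevich, Pantev and Yu [KKPY] built the theory of *atoms* on this result. Atoms are the spectral pieces of quantum multiplication by the Euler field, over the locus fixed by the Hodge group $\mathsf{Hod}$. Those that do not come from codimension two are birational invariants.

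Suppose that a finite group $G$ acts on $X$. Cavenaghi, Katzarkov and Kontsevich [CKK, §4] proposed to distribute the cohomology of the fixed loci $X^g$ among the $G$-equivariant atoms, using the quantum Chen–Ruan cohomology of $[X/G]$. Their construction depends on four conjectures:

1. the blowup formula holds for $[X/G]$;
2. it preserves the untwisted sector;
3. on that sector it agrees with Iritani's formula;
4. it is compatible with the inclusions attached to pairs of subgroups $H_1\triangleleft H_2<G$.

The orbifold blowup formula is still treated as conjectural in the recent lectures [L]. We prove it in a more general form. Throughout, a *stack* is a smooth proper Deligne–Mumford stack over $\mathbb C$, of pure dimension and with projective coarse space. Generic stabilizers are allowed.

**Theorem A** (= Theorem 2.2). *Let $\widetilde X$ be the blowup of a stack $X$ along a smooth center $Z$ with weights $a_1,\dots,a_r$. After an invertible change of variables, the quantum connection of $\widetilde X$, with its pairing, is the direct sum of that of $X$ and $\sum a_i-1$ copies of that of $Z$. The quantum connection of a weighted projective bundle over $Z$ is likewise the sum of $\sum a_i$ copies of that of $Z$.*

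For varieties and all $a_i=1$, these are the theorems of Iritani and of Iritani–Koto [IK]; see [GYY] for simple wall-crossings of varieties. Toric stacks are treated in [GW, I2]. For $r=1$, Theorem A computes the quantum cohomology of a root stack.

**Theorem B** (= Corollary 6.3). *The four conjectures above hold, and so do their analogues for projective bundles.*

Here the analytic bases are saturated under the grading action, which does not change the atoms (Section 6.2). The obstructions to linearizability in [CKK, §4] thus become unconditional.

**Corollary C** (= Corollary 6.4). *The twisted sectors of a $G$-equivariant atom are invariants of that atom. If a smooth projective $G$-variety $X$ of dimension $n\ge3$ is linearizable, then for every $g\in G$*
$$\sum_{p-q=n-2}h^{p,q}(X^g)\le\sum_{p-q=n-2}h^{p,q}(X).$$

Root stacks make it possible to change the stack structure itself. Write $\mathbf a(Y)$ for the formal sum of the atoms of $Y$.

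**Theorem D** (= Theorem 7.1). *Every atom of a stack is an atom of a smooth projective variety. If $Y$ has dimension $n$ and trivial generic stabilizer, then, modulo atoms of stacks of dimension at most $n-2$,*
$$\mathbf a(Y)\equiv\mathbf a(\overline Y)+\sum_D(k_D-1)\,\mathbf a(\overline D).$$
*Here $D$ runs over prime divisors, $k_D$ is the order of the generic stabilizer of $D$, and a bar denotes a smooth projective model of the coarse space.*

In particular, irrationality of a variety with quotient singularities can be detected on its orbifold, without resolving. In dimension two we obtain:

**Corollary E** (= Corollary 7.2). *An orbifold surface has generically semisimple big quantum cohomology if and only if its coarse space and all its stacky curves are rational.*

This answers Questions 1.3 and 1.7 of Gomez Saltachin [GS], who proved that blowing up non-stacky points preserves semisimplicity. Compare the semiorthogonal decompositions of Ishii and Ueda [IU].

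The master space, the shift operators and the Fourier transforms used below are Iritani's [I1, I3, IK]. Sections 3 and 4 construct them for stacks. The new difficulty is that $\widetilde X$ has twisted sectors inside the exceptional divisor, and the Fourier transform reaches them only after division by fractional powers of a variable. In Section 5 we therefore start from $X$ and $Z$ instead of $\widetilde X$, and replace Iritani's completion argument by a vanishing statement, Proposition 5.2. Sections 6 and 7 contain the applications. Everything is in genus zero, and is formal or non-archimedean.

## 2. Quantum cohomology of stacks

### 2.1. A recap

For a stack $Y$, the components of the inertia stack $IY$ are called *sectors*. Put $H_Y=H^*(IY,\overline{\mathbb Q})$, with the orbifold Poincaré pairing and dual homogeneous bases $\phi_i,\phi^i$. The *degree* of a class is half its cohomological degree plus the age of its sector. Coordinates along odd cohomology are odd variables.

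We use the correlators of [AGV], with $\psi$ the cotangent class of the coarse curve. A node then contributes $\sum\phi_i\otimes\phi^i/(-\psi-\psi')$ to localization formulas, as it does for varieties.

Let $\tau=\sum\tau^i\phi_i$. Set $\deg z=1$, $\deg\tau^i=1-\deg\phi_i$ and $\deg Q^d=c_1(Y)\cdot d$. The quantum connection is
$$\nabla_{\tau^i}=\partial_{\tau^i}+z^{-1}\phi_i\star,\qquad \nabla_\xi=\xi\partial+z^{-1}\xi\star,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}\mathsf{Eu}\star+\mu,$$
where $\xi\in H^2(Y)$, $\xi\partial\, Q^d=(\xi\cdot d)Q^d$ and $\mu=\deg-\frac12\dim Y$. Its fundamental solution is
$$M_Y(\tau)\alpha=\alpha+\sum_{d,n,i}\frac{Q^d}{n!}\Big\langle\alpha,\tau,\dots,\tau,\frac{\phi_i}{z-\psi}\Big\rangle_{0,n+2,d}\phi^i .$$
It preserves the pairing $(h(-z),h'(z))$ and satisfies
$$\partial_{\tau^i}\circ M_Y=M_Y\circ\nabla_{\tau^i},\qquad(\xi\partial+z^{-1}\xi)\circ M_Y=M_Y\circ\nabla_\xi. \tag{2.1}$$
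For a scalar $c$, the string and divisor equations give
$$M_Y(\tau+c+\xi;Q)=e^{(c+\xi)/z}M_Y(\tau;Qe^\xi).$$
For dimension reasons, $\tau$ may also be given a constant term of degree $>1$.

The *Givental cone* consists of the points
$$z+\mathbf t(z)+\sum\frac{Q^d}{n!}\Big\langle\mathbf t(-\psi),\dots,\mathbf t(-\psi),\frac{\phi_i}{z-\psi}\Big\rangle_{0,n+1,d}\phi^i.$$
Each of its tangent spaces has the form $M_Y(\sigma)H_Y[[z]]$ [CCIT1, Appendix B]. The same facts hold in equivariant and twisted theories.

### 2.2. Weighted blowups

A *weighted center* is a smooth closed substack $Z\subset X$ together with a filtration $(I_n)$ of $\mathcal O_X$ of the following form. It is trivial off $Z$. Étale locally, $Z$ is cut out by coordinates $p_1,\dots,p_r$ with fixed positive weights $a_1,\dots,a_r$, and $I_n$ is generated by the monomials of weight at least $n$. We allow $Z$ to be disconnected, and assume $\nu:=\sum a_i-1>0$. The normal bundle has associated graded $N=\bigoplus N_a$.

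The *weighted blowup* $\varphi:\widetilde X\to X$ is the stack-theoretic Proj of $\bigoplus I_n$ [QR]. Locally $p_i=\mathsf e^{a_i}p_i'$, and $\widetilde X$ is the quotient of $\{p'\ne0\}$ by $\mathbb G_m$, which acts on $(\mathsf e,p_1',\dots,p_r')$ with weights $(-1,a_1,\dots,a_r)$. The exceptional divisor is $E=\{\mathsf e=0\}$, with inclusion $\jmath$, and $\mathcal O(1)=\mathcal O(-E)$.

**Lemma 2.1.** *The stack $I\widetilde X$ is the disjoint union of the weighted blowup of $IX$ along $IZ$ (the main sectors) and of sectors lying over $E$ on which $\mathcal O(1)$ has nonzero age (the extra sectors). The cohomology of the main sectors is spanned by pullbacks from $H_X$ and by the classes $\jmath_*(\gamma E^n)$ with $\gamma\in H_Z$. Moreover,*
$$\dim H_{\widetilde X}=\dim H_X+\nu\dim H_Z .$$

*Proof.* An automorphism of a point of $\widetilde X$ is a pair $(g,\zeta)$ fixing it, with $g$ an automorphism of its image in $X$ and $\zeta\in\mathbb G_m$. The pairs with $\zeta=1$ give the main sectors. If $\zeta\ne1$ then $\mathsf e=0$, and we get a bundle of weighted projective spaces $\mathbb P(N^{g\zeta})$ over the sector $Z_g$.

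Rational cohomology is computed by Leray–Hirsch and Mayer–Vietoris, as for ordinary blowups. This gives the spanning set. It also shows that $Z_g$ contributes $\sum_\zeta\operatorname{rk}N^{g\zeta}-1$ new copies of $H^*(Z_g)$. A $g$-eigenline of weight $a$ is fixed by $g\zeta$ for exactly $a$ values of $\zeta$, so this number is $\nu$. ∎

### 2.3. The decomposition theorem

We treat two cases.

- **Blowups.** $\widetilde X$ and $\nu$ are as above, $X'=X\sqcup Z^{\sqcup\nu}$, and $Q$ is the Novikov variable of $X$.
- **Bundles.** $N=\bigoplus N_a$ is a graded vector bundle on a stack $Z$, with positive weights $a_1,\dots,a_r$, and $\varphi:\widetilde X=[(N\smallsetminus0)/\mathbb G_m]\to Z$. Here $\nu=\sum a_i$ and $X'=Z^{\sqcup\nu}$. For a curve class $d$ in $Z$, the monomial $Q^d$ has degree $(c_1(Z)+c_1(N))\cdot d$.

Let $q$ be a variable of degree $\nu$, and let $K=\overline{\mathbb Q}[q^{\pm1/s}]$ with $s$ sufficiently divisible. Let $\lambda_1,\dots,\lambda_\nu\in K$ be the roots of
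$$\lambda^\nu=q\prod_i(-a_i)^{-a_i}.$$
Fix branches of $\log(-a\lambda_j)$ and of $(-\nu\lambda_j)^{1/2}$. Substitute for the Novikov variables of $\widetilde X$ and of the $j$-th copy of $Z$:
$$Q_{\widetilde X}^d=Q^{\varphi_*d}q^{\,c_1(\mathcal O(1))\cdot d},\qquad Q_{Z,j}^d=Q^d\prod_a(-a\lambda_j)^{-c_1(N_a)\cdot d}. \tag{2.2}$$

**Theorem 2.2.** *Let $t$ denote linear coordinates on $H_{\widetilde X}$. There exist $\tau^\circ\in H_{\widetilde X}\otimes K$, a series $\varsigma(t)\in H_{X'}\otimes K[[Q,t]]$ with invertible Jacobian, and an isomorphism*
$$\Psi:H_{\widetilde X}\otimes K[[Q,t,z]]\longrightarrow H_{X'}\otimes K[[Q,t,z]]$$
*with the following properties.*

1. *$\Psi$ carries the quantum connection of $\widetilde X$ at $\tau^\circ+t$ to the pullback by $\varsigma$ of the quantum connection of $X'$. It preserves the pairings.*
2. *All the data are homogeneous, and $\tau^\circ$ involves only positive powers of $q$. At $Q=t=0$, the point $\varsigma$ is the sum of $-\nu\lambda_j\cdot1$ on the copies of $Z$ and of classes of degree $>1$.*
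3. *The data are equivariant under $\mathsf{Hod}$ and under automorphisms of $(X,I_\bullet)$, respectively of $(Z,N)$.*

The product at $\tau^\circ+t$ is well defined. Indeed, once a monomial in $Q,t$ is fixed, homogeneity determines the exponent of $q$, and only finitely many terms have that exponent.

**Example 2.3.** Let $\widetilde X=\mathbb P(1,2)$, the square root of a point of $\mathbb P^1$. Then $\lambda_1=q/4$. At $Q=0$ and twisted coordinate $t$, the nonzero eigenvalue of $\mathsf{Eu}\star$ is $-t^2/4$. It equals $-\lambda_1$ at $t=\pm q^{1/2}$. So for root stacks the base point $\tau^\circ$ can be a nonzero twisted class.

We prove Theorem 2.2 for blowups. The changes needed for bundles are given in Section 5.4.

## 3. The master space

### 3.1. Geometry and coefficients

Let $W$ be the weighted blowup of $X\times\mathbb P^1$ along $Z\times0$, where the coordinate $p_0$ on $\mathbb P^1$ has weight one. From now on $E$ is its exceptional divisor, and $\pi:W\to X$ is the projection. Let $T=\mathbb C^\times$ scale $p_0$, with equivariant parameter $\lambda$. Put $H_W^T=H_T^*(IW,\overline{\mathbb Q})$.

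The fixed locus consists of $\widetilde X=\{p_0'=0\}$, of $Z=\{\mathsf e=p_1'=\dots=p_r'=0\}$, and of $X=X\times\infty$. The torus acts trivially on each of these three stacks. We record their data, using two further variables $x,y$ of degree one.

| $F$ | weights $w$ on $N_F$ | $c=\sum w$ | $S_F$ | solutions $\lambda_0$ of $\prod(w\lambda)^w=S_F$ |
|---|---|---|---|---|
| $\widetilde X$ | $1$ | $1$ | $x$ | $x$ |
| $Z$ | $1,-a_1,\dots,-a_r$ | $-\nu$ | $q^{-1}$ | $\lambda_1,\dots,\lambda_\nu$ |
| $X$ | $-1$ | $-1$ | $y^{-1}$ | $-y$ |

The normal bundles are $\mathcal O(1)$, $\mathcal O\oplus N$ and $\mathcal O$, and
$$[\widetilde X]+[E]-[X]=\lambda. \tag{3.1}$$
Lemma 2.1 applies to $W$. Since $p_0$ has weight one, the extra sectors of $W$ are exactly those of $\widetilde X$. They are the sectors on which $\mathcal O(\widetilde X)$ has nonzero age.

To a curve class $\beta$ in $W$ attach the monomial
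$$\mathsf m(\beta)=Q^{\pi_*\beta}x^{[\widetilde X]\cdot\beta}y^{[X]\cdot\beta}q^{-[E]\cdot\beta}.$$
Its degree is $c_1(W)\cdot\beta$, because $c_1(W)=\pi^*c_1(X)+[\widetilde X]+[X]-\nu[E]$. A general orbit in a fiber of $E\to Z$, parametrized by $T$, has monomial $xq$. An orbit joining $Z$ to $X$ has monomial $y/q$.

Choose an ample class $\omega$ on $X$, integral on effective curve classes, such that $\varphi^*\omega+c_1(\mathcal O(1))$ is ample. Then $\pi^*\omega+[\widetilde X]$ and $[X]$ are nef, and $2\pi^*\omega+[\widetilde X]+[X]$ is ample. In particular:
$$\text{if }\beta\ne0\text{ is effective and }\pi_*\beta=0,\text{ then }[\widetilde X]\cdot\beta,\ [X]\cdot\beta\text{ are }\ge0\text{ and not both }0. \tag{3.2}$$

Let $\theta=\sum\theta^iv_i$ range over a finite-dimensional graded subspace $V^+\subset H_W^T$ containing the space $V$ of Section 5.1. Put
$$\mathcal N=\overline{\mathbb Q}[[\mathsf m(\beta),\theta]],\qquad\mathcal M=H_W^T[z]\,\widehat\otimes\,\mathcal N,\qquad M_W=M_W(\theta),$$
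and let $\mathfrak n$ be the maximal ideal of $\mathcal N$.

Finally, let $\Lambda\supset\mathcal N$ be the ring of formal series over $K$ in $\theta$ and the monomials
$$Q^dx^iy^j,\qquad d\text{ effective},\quad i+\omega\cdot d\in\tfrac1s\mathbb Z_{\ge0},\quad j\in\mathbb Z_{\ge0}.$$
Let $\mathfrak m\subset\Lambda$ be the ideal of series without constant term, so that $\Lambda/\mathfrak m=K$.

### 3.2. Localization

On a sector $F_g$, split $N_F$ into eigenbundles for $T$ and $g$. To a Chern root $\rho$ with weight $w$ and age $f\in[0,1)$ attach
$$\ell=w\lambda+\rho-fz .$$
Let $M_F^{\rm tw}$ be the fundamental solution of $F$ twisted by the inverse equivariant Euler class of $N_F$. By virtual localization [GP], the coefficients of $M_W$ are homogeneous rational functions of $\lambda$ and $z$. Their expansions at $z=0$ and at $\lambda=\infty$ therefore agree.

**Lemma 3.1.** *Let $m\in H_W^T$.*

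1. *The expansion of $M_Wm|_F$ at $z=0$ lies in $M_F^{\rm tw}(\sigma')\big(H_F[\lambda^{\pm1}][[z]]\widehat\otimes\mathcal N\big)$, for some $\sigma'\equiv0\bmod\mathfrak n$ independent of $m$.*
2. *Let $F$ be $\widetilde X$ or $X$. On a sector where $N_F$ has age $f$, the contribution of a class $\beta$ to any $\theta$-coefficient of $M_Wm|_F$ lies in*
$$\prod_{b=1}^n(\ell+bz)^{-1}\,H_F[\lambda,z^{\pm1}].$$
*Here either $n=0$, or $\beta=\beta'+\beta''$ with $\beta',\beta''$ effective, $\pi_*\beta'=0$ and $[F]\cdot\beta'=n-f$.*

*Proof.* Call a component of a fixed stable map a *leg* if it is not mapped into the fixed locus. A leg covers an orbit closure, so $\pi$ contracts it.

(1) This is the argument of [Br, CCIT2, FL]. In $zM_W1|_F$ the last marked point maps to $F$. Let $\mathbf t(z)$ be $\theta|_F$ plus the contributions in which this point lies on a leg. In every other contribution it lies on a maximal connected subcurve mapped to $F$, to which trees are attached along legs. Each tree contributes as it does to $\mathbf t(z)$, except that the factor $1/(z-\psi)$ becomes the node-smoothing factor. This amounts to inserting $\mathbf t(-\psi)$ at the node.

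Hence $zM_W1|_F$ is the point of the twisted cone with input $\mathbf t(z)$. Differentiating $\theta$ in the direction $m$ shows that $M_Wm|_F$ is tangent to the cone at this point.

(2) If the last marked point is not on a leg, then $\psi$ is nilpotent and the contribution is a Laurent polynomial in $\lambda,z$. Suppose it is on a leg of class $\beta'$. The leg meets the divisor $F$ only there, with contact order $k=[F]\cdot\beta'>0$. The leading coefficient of the map gives $-k\psi=w\lambda+c_1(N_F)$.

The order $k$ is congruent modulo $\mathbb Z$ to the age of $N_F$ at the marked point, whose sector is opposite to that of the output. So $k+f$ is a positive integer, and
$$\frac1{z-\psi}=\frac k{\ell+(k+f)z}.$$
No other factor involves $z$. Clearing these denominators leaves a Laurent polynomial in $\lambda,z$. It is polynomial in $\lambda$, because the expansion of $M_Wm$ in $1/z$ has coefficients in $H_W^T$. ∎

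### 3.3. Shift operators

For $k\in\mathbb Z$, define operators on $H_F$-valued rational functions by
$$\mathcal S_F^k=\prod_\ell\frac{\prod_{b\le0}(\ell+bz)}{\prod_{b\le-wk}(\ell+bz)}\;e^{-kz\partial_\lambda}\qquad(b\in\mathbb Z).$$
On localized equivariant cohomology put $\mathcal S=\bigoplus_FS_F^{-1}\mathcal S_F$.

**Proposition 3.2.** *There are continuous $\mathcal N[z]$-linear operators $\mathsf x,\mathsf y$ on $\mathcal M$ with*
$$M_W\,\mathsf x=x\,\mathcal S\,M_W,\qquad M_W\,\mathsf y=y\,\mathcal S^{-1}M_W .$$

*Proof.* We follow [BMO, I1], keeping track of ages. Let $k=\pm1$. Let a second torus, with parameter $z$, act on $\mathbb P^1$ with tangent weight $-z$ at $0$. Let $\mathcal E\to\mathbb P^1$ be the $W$-bundle associated with the line bundle that has weights $\lambda$ at $0$ and $\lambda-kz$ at $\infty$. Equivariant classes and line bundles on $W$ extend to $\mathcal E$, so $\theta$ and $\mathsf m$ make sense there. A constant section through $F$ has monomial $S_F^{-k}$.

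Define $\mathbb S_k$ by summing over section classes:
$$(m',\mathbb S_km)=\sum_{\hat\beta,n}\frac{\mathsf m(\hat\beta)}{n!}\langle\iota_{0*}m',\iota_{\infty*}m,\theta,\dots,\theta\rangle^{\mathcal E}_{0,n+2,\hat\beta}.$$
The moduli stacks are proper, so the coefficients of $\mathbb S_k$ are polynomial in $\lambda,z$.

Now localize. A fixed map has one horizontal component, with stack structure only over $0$ and $\infty$. This component maps to some $F\times\mathbb P^1$ and is constant in the coarse space of $F$. It is determined by its value at $1$ and its monodromy. So these components are parametrized by $IF$, and their fixed deformation theory is unobstructed.

The curves over $0$ and $\infty$, together with their nodes, sum to $M_W(-z)m'|_F$ and $e^{-kz\partial_\lambda}(M_Wm|_F)$. The factors $\mp z$ coming from $\iota_{0*},\iota_{\infty*}$ cancel against the motion of the two ends along $\mathbb P^1$.

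Let $F_g$ be the sector at $\infty$. A Chern root $\rho$ of weight $w$ and age $f$ gives a line bundle of degree $-wk$ on the horizontal component. Its monomial sections have orders $b\in-f+\mathbb Z$ at $0$, and weights $w\lambda+\rho+bz$. Those with $0\le b\le-wk$ span $H^0$, and those with $-wk<b<0$ span $H^1$. The horizontal component thus contributes
$$\frac1{e_T(N_F^g)}\prod_\ell\frac{\prod_{b\le0}(\ell+bz)}{\prod_{b\le-wk}(\ell+bz)}\qquad(b\in\mathbb Z).$$
The first factor is the one in the localized pairing of $W$. Hence
$$(m',\mathbb S_km)=(M_W(-z)m',\mathcal S^kM_Wm),$$
which says that $M_W\mathbb S_k=\mathcal S^kM_W$.

Put $\mathsf x=x\mathbb S_1$ and $\mathsf y=y\mathbb S_{-1}$. They preserve $\mathcal M$, because $xS_F^{-1}\in\{1,xq,xy\}$ and $yS_F\in\{xy,y/q,1\}$ lie in $\mathcal N$. ∎

## 4. Fourier transforms

### 4.1. Definition

Stirling's series
$$\Gamma_z(\ell)=\exp\Big(\frac{\ell\log\ell-\ell}z+\frac12\log\ell+\sum_{n\ge2}\frac{B_n}{n(n-1)}\Big(\frac z\ell\Big)^{n-1}\Big)$$
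satisfies $\Gamma_z(\ell)=\ell\,\Gamma_z(\ell-z)$. Put $\Delta_F=\prod_\ell\Gamma_z(\ell)$, expanded at $\lambda=\infty$. Then $\mathcal S_F=\Delta_Fe^{-z\partial_\lambda}\Delta_F^{-1}$.

Fix $F$ and a solution $\lambda_0$ from the table, and set $\log S_F=\sum w\log(w\lambda_0)$. Write $\lambda=\lambda_0e^v$, and define $u=v+O(v^2)$ by $e^v(1-v)=1-u^2/2$. Then
$$S_F^{\lambda/z}\Delta_F^{-1}=e^{c\lambda_0(1-u^2/2)/z}\prod(w\lambda_0)^{-\rho/z}\cdot U,$$
where
$$U=e^{-v\,c_1(N_F)/z}\prod(w\lambda)^{f-1/2}\,\big(1+O(\lambda^{-1})\big).$$
For $h\in H_F[z^{\pm1}]((\lambda^{-1}))$ define
$$\mathcal F(h)=(c\lambda_0)^{1/2}\exp\Big(\frac{z\,\partial_u^2}{2c\lambda_0}\Big)\big(Uh\,\partial_ue^v\big)\Big|_{u=0}.$$
Up to a constant multiple of $z^{1/2}$, the series $e^{c\lambda_0/z}\prod(w\lambda_0)^{-\rho/z}\mathcal F(h)$ is the stationary phase expansion at $\lambda_0$ of $\int S_F^{\lambda/z}\Delta_F^{-1}h\,d\lambda$.

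Such expansions annihilate total derivatives, so they are invariant under $\lambda\mapsto\lambda+z$. They also commute with differentiation in $S_F$. Therefore
$$\mathcal F(\mathcal S_Fh)=S_F\,\mathcal F(h),\qquad\mathcal F(\lambda h)=\Big(zS_F\partial_{S_F}+\lambda_0-\frac{c_1(N_F)}c\Big)\mathcal F(h). \tag{4.1}$$
The map $\mathcal F$ is linear over the cohomology of each sector, and
$$\mathcal F(\gamma\lambda^n)=(c\lambda_0)^{1/2}\prod(w\lambda_0)^{f-1/2}\cdot\lambda_0^n\big(\gamma+O(\lambda_0^{-1})\big). \tag{4.2}$$

### 4.2. The transforms lie on the cones

Put $\mathcal A_F=\overline{\mathbb Q}[S_F^{\pm1/s}]\widehat\otimes\mathcal N$. Use the Novikov variables $Q_F^d=\mathsf m(d)\prod(w\lambda_0)^{-\rho\cdot d}$ for $F$. They equal $Q^d$ for $X$, and agree with (2.2) for $\widetilde X$ and $Z$.

**Proposition 4.1.** *There are a unique $\sigma_F\in H_F\otimes\mathcal A_F$, lying in $H^{\ge4}(F)$ modulo $\mathfrak n$, and a unique map $P_F:\mathcal M\to H_F\otimes\mathcal A_F[[z]]$, such that*
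$$\mathcal F(M_Wm|_F)=M_F(\sigma_F)\,P_Fm .$$
*Both are homogeneous: $\sigma_F$ has degree one, and $P_F$ has degree $-\frac12(\operatorname{rk}N_F-1)$.*

*Proof.* **Step 1: removing the twist.** Our stacks are quotient stacks [Kr], so Tseng's quantum Riemann–Roch theorem applies ([Ts]; see [CCIT1, Theorem 4.1]). It states that the cone twisted by $\exp\sum s_k\mathrm{ch}_k$ is the image of the untwisted cone under
$$\exp\sum_{l,n,f}s_{l+n-1}\,\frac{B_n(f)}{n!}\,\mathrm{ch}_l(N^{(f)})\,(-z)^{n-1},$$
where $N^{(f)}$ is the eigenbundle of age $f$ and $s_{-1}=0$.

For the part of $N_F$ of weight $w$, take $s_0=-\log(w\lambda)$ and $s_k=(k-1)!(-w\lambda)^{-k}$. By Stirling's formula, the product of these operators is $\Delta_F$, up to the exponential of a scalar divided by $z$. The specialization of $s_k$ for $k\ge1$ converges $\lambda^{-1}$-adically, and homogeneity makes each coefficient a monomial in $\lambda$. The parameter $s_0$ only rescales sectors and Novikov variables.

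Tangent spaces map to tangent spaces. So Lemma 3.1(1) gives
$$U\cdot M_Wm|_F\cdot\partial_ue^v=M_F(\sigma(u))R(u),$$
with $R$ a power series in $u,z$ and $\sigma$ independent of $m$. Modulo $\mathfrak n$, the class $\sigma(u)$ is the coefficient of $z^{-1}$ in $\log U$. This is $-v\,c_1(N_F)$ plus a class in $H^{\ge4}(F)$.

**Step 2: the Gaussian operator.** We use a variant of the argument of [CG, IK]. Let $\sigma$ and $R$ evolve in a formal time $\epsilon$ by
$$\partial_\epsilon\sigma=\tfrac12\,\partial_u\sigma\star_\sigma\partial_u\sigma,\qquad\partial_\epsilon R=\tfrac12\big(z\partial_u^2+2C\partial_u+(\partial_uC)\big)R,\qquad C=\partial_u\sigma\star_\sigma .$$
By (2.1), $M_F(\sigma)R$ then solves the heat equation $\partial_\epsilon=\frac z2\partial_u^2$.

Modulo $\mathfrak n$, the first equation takes place in the nilpotent ring $H^{>0}(F)$. Its solution is polynomial in $\epsilon$ and changes only in $H^{\ge4}(F)$. At each higher order in $\mathfrak n$ the equation is linear, and its homogeneous part is nilpotent because it raises cohomological degree. So the solution is again polynomial in $\epsilon$. The same reasoning applies to $R$ at each order in $(\mathfrak n,z)$. We may therefore set $\epsilon=1/(c\lambda_0)$ and $u=0$, which proves existence.

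**Step 3: uniqueness.** Take $m=1$. Modulo $\mathfrak n$ the equation reads $\mathcal F(1)=e^{\sigma_F/z}P_F1$. By (4.2), $P_F1$ is invertible in $H^*(F)[[z]]$, so $\sigma_F$ is determined modulo $\mathfrak n$. At the first order where two solutions differ, their differences satisfy
$$z^{-1}\delta\sigma\cup P_F1+\delta(P_F1)=0,$$
so both vanish. The degrees follow from (4.2). ∎

Put $\varsigma_F=c\lambda_0+\sigma_F$. For $F=Z$ we write $P_j,\varsigma_j$ for the data at $\lambda_j$. By Proposition 3.2 and (4.1),
$$P_F\,\mathsf x=xP_F,\qquad P_F\,\mathsf y=yP_F. \tag{4.3}$$

The classes $[\widetilde X],[X],[E]$ define the derivations $x\partial_x,\ y\partial_y,\ -q\partial_q$. Let $\xi$ be one of these classes or a class in $\pi^*H^2(X)$, and write $\xi|_F=\xi_F+w\lambda$. Then $\xi\partial S_F=wS_F$, and
$$\xi\partial\,Q_F^d=(\kappa_F(\xi)\cdot d)\,Q_F^d,\qquad\kappa_F(\xi):=\xi_F-w\,c_1(N_F)/c .$$
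Equations (2.1) and (4.1) give
$$P_F\nabla_{\theta^i}=\big(\partial_{\theta^i}+z^{-1}(\partial_{\theta^i}\varsigma_F)\star\big)P_F,\qquad P_F\nabla_\xi=\big(\xi\partial+z^{-1}(\kappa_F(\xi)+\xi\partial\varsigma_F)\star\big)P_F. \tag{4.4}$$
The operators on the right form the pullback by $\varsigma_F$ of the quantum connection of $F$. Note that $\kappa_F([\widetilde X])=\kappa_F([X])=0$ for every $F$.

### 4.3. A common ring

So far the transforms are defined over three different rings. We now compare them, monomial by monomial.

**Proposition 4.2.**

1. *For every $F$, the series $\varsigma_F$ is defined over $\Lambda$, and $P_F$ over $\Lambda[[z]]$.*
2. *Let $\theta=0$, and let $m\in H_W^T$ be supported on a sector where $\mathcal O(\widetilde X)$ has age $f_0$. Then $P_Fm$ is divisible by $x^{f_0}$ for every $F$.*
3. *For such $m$, at $\theta=0$ and modulo $\mathfrak m$,*
$$x^{-f_0}P_{\widetilde X}m\equiv m|_{\widetilde X,\,\ell=0}+O(q^{>0}),\qquad P_Xm\equiv m|_{X,\,\lambda=0}+O(q^{<0}),$$
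*and $P_jm\equiv(1+O(q^{<0}))\,\mathcal F(m|_Z)$. Also $\varsigma_{\widetilde X}\equiv O(q^{>0})$ and $\varsigma_X\equiv O(q^{<0})$.*

*Proof.* (1) For $Z$ this is clear. Let $F$ be one of the two divisors, and put $x_F=S_F^w$, which is $x$ or $y$. On a sector of age $f$ we have $\mathcal S_F^w1=\ell$. The two formulas (4.1) therefore give $x_F\partial_{x_F}\mathcal F(1)=f\mathcal F(1)$, and (4.2) gives $\mathcal F(1)=x_F^f$. Hence
$$\mathcal F(h_j)=x_F^{f-j},\qquad h_j:=\mathcal S_F^{-wj}1=\frac{\prod_{b\le0}(\ell+bz)}{\prod_{b\le j}(\ell+bz)}. \tag{4.5}$$

The $h_j$ with $j\le n$ span the module in Lemma 3.1(2) over $H^*(F_g)[z^{\pm1}]$. The monomials of $\mathcal F(M_Wm|_F)$ are thus of the form $\mathsf m(\beta)x_F^{f-j}$ with $j\le n$. They lie in $\Lambda$. This is clear if $n=0$, and otherwise holds because $\mathsf m(\beta')x_F^{f-n}\in\Lambda$.

Since $\mathcal F(M_W1|_F)\equiv1\bmod\mathfrak n$, we have $\sigma_F\equiv0$ and $P_F1\equiv1$. Expanding,
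$$\mathcal F(M_W1|_F)=1+\sigma_F/z+(P_F1-1)+\cdots.$$
The omitted terms involve some $Q_F^d$ with $d\neq0$, or are at least quadratic in $\sigma_F$ and $P_F1-1$. So $\sigma_F$ is determined order by order using only sums and products of monomials of $\Lambda$. The same then holds for $P_F=M_F(\sigma_F)^{-1}\mathcal FM_W$. By homogeneity, each monomial in $Q,x,y,\theta,z$ occurs in a given matrix entry with just one power of $q$. So the series are defined over $\Lambda$ and $\Lambda[[z]]$.

(2) At $\theta=0$ the curves have two marked points. Hence $[\widetilde X]\cdot\beta\equiv f_0-f\bmod\mathbb Z$, where $f$ is the age of $\mathcal O(\widetilde X)$ on the output sector. This age is zero unless $F=\widetilde X$. With (4.5), every monomial of $\mathcal F(M_Wm|_F)$ has $x$-exponent $i\equiv f_0$. Since $\omega\cdot d$ is an integer and $i+\omega\cdot d\ge0$, we get $i+\omega\cdot d\ge f_0$.

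(3) The displayed main terms come from $\beta=0$. Consider a surviving monomial $\mathsf m(\beta)S_F^e$ with $\beta\neq0$, so that $\pi_*\beta=0$. For $F=\widetilde X$ we must have $[X]\cdot\beta=0$, and the exponent of $q$ is $[\widetilde X]\cdot\beta>0$ by (3.1) and (3.2). For $F=X$ we must have $[\widetilde X]\cdot\beta=0$, and the exponent is $-[X]\cdot\beta<0$. For $F=Z$ both intersection numbers would vanish, which (3.2) excludes. ∎

### 4.4. Pairings

Set
$$P=P_{\widetilde X},\qquad P'=(P_X,\nu^{-1}P_1,\dots,\nu^{-1}P_\nu).$$

**Lemma 4.3.** *For all $m,m'\in\mathcal M$ we have $\big((Pm)(-z),Pm'\big)=\big((P'm)(-z),P'm'\big)$.*

*Proof.* Let $(\ ,\ )_F$ be the pairing on $IF$ with weight $1/e_T(N_F^g)$. Let $\operatorname{Res}$ denote the coefficient of $\lambda^{-1}$ at $\lambda=\infty$. Put
$$\langle h,h'\rangle_F=\sum_{k\in\mathbb Z}S_F^{-k}\operatorname{Res}\big(h(-z),\mathcal S_F^kh'\big)_F .$$
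Take $h=M_Wm$ and $h'=M_Wm'$. By Proposition 3.2, each $(h(-z),\mathcal S^kh')$ has coefficients polynomial in $\lambda$. Hence $\sum_F\langle h,h'\rangle_F=0$. It therefore suffices to prove, for all $h,h'\in H_F[z^{\pm1}]((\lambda^{-1}))$, that
$$\langle h,h'\rangle_F=\frac1{c|c|}\sum_j\big((\mathcal F_jh)(-z),\mathcal F_jh'\big). \tag{4.6}$$
In this proof $\lambda_j$ and $\mathcal F_j$ denote the $|c|$ solutions for $F$ and their transforms.

The definition of $\mathcal S_F$ gives
$$((\mathcal S_Fh)(-z),h')_F=e^{z\partial_\lambda}(h(-z),\mathcal S_Fh')_F.$$
So applying $\mathcal S_F$ to either argument multiplies $\langle\ ,\ \rangle_F$ by $S_F$. The powers $1,\dots,\lambda^{|c|-1}$ form a basis over Laurent series in $\mathcal S_F^{-\operatorname{sgn}c}$. By (4.2), the matrix of $(\mathcal F_j)_j$ in this basis has a Vandermonde leading term, so it is invertible. Thus
$$\langle h,h'\rangle_F=\sum_{i,j}\big((\mathcal F_ih)(-z),C_{ij}\mathcal F_jh'\big),$$
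where the $C_{ij}$ are cohomology-valued Laurent series in a root of $\lambda_0^{-1}$.

Next, $\langle h,\lambda h'\rangle_F-\langle\lambda h,h'\rangle_F=zS_F\partial_{S_F}\langle h,h'\rangle_F$. By (4.1) this means
$$zS_F\partial_{S_F}C_{ij}=(\lambda_j-\lambda_i)C_{ij}.$$
Comparing leading terms shows that $C_{ij}=0$ for $i\ne j$, and that $C_{jj}$ is independent of $S_F$.

To find $C_{jj}$, take $h=\gamma$ and $h'=\gamma'\lambda^n$. Put $A_j=\lambda_j^{n+1}/\prod_{f=0}(w\lambda_j)$. By definition the leading term of $\langle h,h'\rangle_F$ is $|c|^{-1}\sum_jA_j(\gamma,\gamma')$. By (4.2) it is also $c\sum_jA_j(\gamma,C_{jj}\gamma')$. Varying $n$ gives $C_{jj}=1/(c|c|)$. ∎

## 5. Proof of the decomposition theorem

### 5.1. A basis

For $\alpha\in H_X$, $\gamma\in H_Z$ and $n\ge1$, consider the classes $\pi^*\alpha$ and $\eta_n(\gamma)=\lambda^{n-1}\jmath_*\gamma$ on the main sectors of $W$. They satisfy
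$$\eta_n(\gamma)|_X=0,\qquad\eta_n(\gamma)|_Z=\gamma\lambda^n .$$
Let $V\cong H_{X'}$ be the span of the $\pi^*\alpha$ and of the $\eta_n(\gamma)$ with $n\le\nu$. Let $J\subset H_W^T$ be the sum of the cohomology of the extra sectors and the ideal generated by $[\widetilde X]$ and $[X]$. Elements of $J$ restrict to zero on $IZ$.

**Lemma 5.1.**

1. *Every class in $H_W^T$ is congruent modulo $J$ to a finite sum $\pi^*\alpha+\sum_{n\ge1}\eta_n(\gamma_n)$.*
2. *The map $P':V\otimes\Lambda[[z]]\to H_{X'}\otimes\Lambda[[z]]$ is an isomorphism.*

*Proof.* (1) By Lemma 2.1 and equivariant formality, the cohomology of the main sectors is generated over $\overline{\mathbb Q}[\lambda]$ by $\pi^*\alpha$, $[X]\pi^*\alpha$ and $[E]^n\jmath_*\gamma$. Now use $\lambda\equiv[E]\bmod J$ and $[E]\pi^*\alpha=\eta_1(\alpha|_Z)$.

(2) It suffices to work modulo $(\mathfrak m,z)$, where Proposition 4.2(3) applies. Divide the rows belonging to $Z$ by $\nu^{-1}$ times the unit prefactor in (4.2). Divide the columns $\eta_n(\gamma)$ by $q^{n/\nu}$. The entries now lie in $\overline{\mathbb Q}[q^{-1/s}]$.

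The constant term of this matrix is block triangular. Its diagonal blocks are the identity of $H_X$ and the Vandermonde matrix $((\lambda_jq^{-1/\nu})^n)_{j,n}\otimes\mathrm{id}_{H_Z}$. So the determinant is nonzero. Being homogeneous, it is a unit of $K$. ∎

### 5.2. A vanishing statement

**Proposition 5.2.** *Let $D:\mathcal M\to\Lambda[[z]]$ be continuous and $\mathcal N[z]$-linear. Assume that $D\mathsf x=xD$, $D\mathsf y=yD$ and $D(V)=0$. Then $D=0$.*

*Proof.* Suppose $D\ne0$. Give $Q^dx^i$ the order $i+2\omega\cdot d$, and give each coordinate of $\theta$ the order one. Let $\mathfrak i$ be the ideal of terms of positive order. Modulo $\mathfrak i$, the ring $\Lambda$ becomes $K[[y]]$ and $\mathcal N$ becomes $\overline{\mathbb Q}[[y/q]]$. Write
$$\mathsf x\equiv\sum_k(y/q)^k\mathsf x_k,\qquad\mathsf y\equiv\sum_k(y/q)^k\mathsf y_k\pmod{\mathfrak i}.$$

Among the monomials in $Q,x,\theta$ that occur in values of $D$, choose one of least order. Let $D'$ be its coefficient. Then $D'$ is a nonzero map to $K[[y,z]]$ that factors through the reduction modulo $\mathfrak i$, and
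$$D'\mathsf x=0,\qquad D'\mathsf y=yD'.$$
Take the lowest nonzero coefficient of $D'$ in $y$, and then its lowest nonzero coefficient in $z$. This gives a nonzero linear map $D_0:H_W^T\to K$ with $D_0(V)=0$. We show that $D_0$ kills all the generators in Lemma 5.1(1).

**Case 1: multiples of $[\widetilde X]$ and $[X]$.** We have $M_W\equiv1\bmod\mathfrak n$. By Proposition 3.2, at $z=0$ the operators $\mathsf x_0$ and $\mathsf y_0$ are multiplication by $[\widetilde X]$ and $[X]$, as one checks on the fixed loci. So $D_0$ kills their images.

**Case 2: extra sectors.** Let $m$ be supported on an extra sector. As in Proposition 4.2(2), at $\theta=0$ every monomial of $M_Wm|_Z$ and $M_Wm|_X$ has non-integral $x$-exponent. These monomials lie in $\mathfrak i$. On $\widetilde X$, the operator $y\mathcal S^{-1}$ carries the factor $xy\in\mathfrak i$. Hence $\mathsf ym\equiv0\bmod\mathfrak i$. It follows that $yD'(m)=0$, and so $D_0(m)=0$.

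**Case 3: the classes $\eta_n(\gamma)$.** Let $m=\eta_n(\gamma)$. Since $m|_X=0$, we have $\mathsf y_0m=0$. The relation $D'\mathsf ym=yD'm$ therefore gives
$$D_0(\mathsf y_1m|_{z=0})=q\,D_0(m).$$
Take the coefficient of $y/q$ in $M_W\mathsf ym=y\mathcal S^{-1}M_Wm$, and restrict it to $IZ$. This gives $\mathsf y_1m|_Z=\mathcal S_Z^{-1}(\gamma\lambda^n)$. At $z=0$ the right side is
$$\gamma\,\lambda^{n-1}\prod_{i=1}^r(\rho_i-a_i\lambda)^{a_i},$$
where the $\rho_i$ are the Chern roots of $N$. Its leading term is a nonzero constant times $\gamma\lambda^{n+\nu}$.

By Lemma 5.1(1), $\mathsf y_1m|_{z=0}$ is congruent modulo $J$ to that constant times $\eta_{n+\nu}(\gamma)$, plus classes $\pi^*\alpha$ and $\eta_k(\gamma_k)$ with $k<n+\nu$. Cases 1 and 2 give $D_0(J)=0$. Starting from $D_0(V)=0$, induction shows that $D_0$ kills every $\eta_n(\gamma)$.

Thus $D_0=0$, a contradiction. ∎

### 5.3. Conclusion of the proof

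Define $\Phi=P\circ(P'|_V)^{-1}$. By (4.3), Proposition 5.2 applies to each component of $P-\Phi P'$. Hence
$$P=\Phi P'\quad\text{on all of }\mathcal M. \tag{5.1}$$
By (4.4) and Lemma 4.3, $\Phi$ intertwines the pulled-back connections and preserves the pairings.

**Invertibility.** Lemma 2.1 shows that $H_W^T$ surjects onto $H_{\widetilde X}$ under $m\mapsto m|_{\widetilde X,\,\ell=z=0}$. Choose homogeneous classes $m_b$ mapping to a basis, each supported on one sector, where $\mathcal O(\widetilde X)$ has age $f_b$. At $\theta=0$ we have
$$x^{-f_b}Pm_b=\Phi(x^{-f_b}P'm_b),$$
and Proposition 4.2(2) shows that the argument of $\Phi$ is defined over $\Lambda[[z]]$.

Modulo $(\mathfrak m,z)$, the matrix of the vectors $x^{-f_b}Pm_b$ is the identity plus positive powers of $q$. Its determinant is homogeneous, hence equal to $1$. So $\Phi$ is surjective. It is a square matrix by Lemma 2.1, so it is invertible. Put $\Psi=\Phi^{-1}$.

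**The change of variables.** Write $\varsigma_{\widetilde X}=\tau^\circ+t$ with $\tau^\circ$ defined over $K$ and $t\equiv0\bmod\mathfrak m$. Put $\varsigma=(\varsigma_X,\varsigma_1,\dots,\varsigma_\nu)$. Applying (4.4) to $1$ gives, at $z=0$,
$$(\partial_{\theta^i}t)\star P1=Pv_i,\qquad(\partial_{\theta^i}\varsigma)\star P'1=P'v_i .$$
Both $P|_V$ and $P'|_V$ are invertible. Hence so are the Jacobians of $t$ and $\varsigma$ along $V$. We may therefore replace $\theta$ by coordinates $(t,\theta')$, where $\theta'$ are coordinates on $V^+/V$.

**Removing the auxiliary variables.** Let $\partial$ be one of $x\partial_x$, $y\partial_y$, $\partial_{\theta'}$, taken at fixed $t$. Since $\kappa_F$ kills $[\widetilde X]$ and $[X]$, compatibility with the connections reads
$$z\,\partial\Psi+((\partial\varsigma)\star)\Psi=0 .$$
Setting $z=0$ gives $\partial\varsigma=0$, and then $\partial\Psi=0$. So $\varsigma$ and $\Psi$ depend only on $Q,q,t,z$. In particular they do not depend on $V^+$.

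**The remaining properties.** Let $\mathsf d$ be the derivation that multiplies each monomial in $Q,q,t$ by its degree. On both sides $\nabla_{\mathsf d}=\mathsf d+z^{-1}\mathsf{Eu}\star$. The degrees in Proposition 4.1 say that $\Psi$ intertwines the operators $z\partial_z+\mathsf d+\mu$. Subtracting, it intertwines $\nabla_{z\partial_z}$. This proves (1).

Property (2) follows from Propositions 4.1 and 4.2(3). For (3), take $V^+=V$. Virtual classes and Chern classes are algebraic and natural, so $V$, $M_W$, $M_F$ and $\mathcal F$ are equivariant. The uniqueness in Proposition 4.1 gives the rest. ∎

### 5.4. Weighted projective bundles

Let $\pi:W\to Z$ be the weighted projectivization of $N\oplus\mathcal O$. Here $\mathcal O$ has weight one and is scaled by $T$. The fixed loci are $\widetilde X$ and $Z$. The table of Section 3.1 holds without the row $X$, and without the weight $1$ in the row $Z$. Omit $y$ and $[X]$, define the class $[E]$ by (3.1), and choose $\omega$ on $Z$. The count in Lemma 2.1 gives $\dim H_{\widetilde X}=\nu\dim H_Z$.

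Sections 3 and 4 apply unchanged, with $\mathsf y=q\mathbb S_{-1}$ and $P_F\mathsf y=qP_F$. This operator preserves $\mathcal M$, since $qS_F\in\{xq,1\}$.

Now $H_W^T/J=H_Z[\lambda]$. Let $V$ be the span of the classes $\lambda^n\pi^*\gamma$ on the main sectors, for $0\le n<\nu$. Lemma 5.1(2) reduces to its Vandermonde block.

In Proposition 5.2 the relation becomes $D\mathsf y=qD$. Case 1 is needed only for $[\widetilde X]$, and Case 2 is the same. In Case 3, modulo $(\mathfrak i,z)$ the operator $\mathsf y$ multiplies $m|_Z$ by $\prod(\rho_i-a_i\lambda)^{a_i}$. This has degree $\nu$ in $\lambda$, so the same induction works. Section 5.3 then completes the proof of Theorem 2.2. ∎

## 6. Chen–Ruan atoms of group actions

### 6.1. The untwisted sector

Let $\Gamma$ be a finite group and $\widehat Y\to Y$ a $\Gamma$-torsor. Each sector of $Y$ determines a conjugacy class $[\gamma]$ in $\Gamma$, so $H_Y=\bigoplus H_Y^{[\gamma]}$. Pullback identifies $H_Y^{[1]}$ with $(H_{\widehat Y})^\Gamma$.

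Fix such a torsor on $X$, or on $Z$ in the bundle case, and pull it back to all the stacks above. Push Novikov variables forward along the covers.

**Theorem 6.1.** *We have $\tau^\circ\in H^{[1]}_{\widetilde X}\otimes K$, and $\varsigma$ identifies the loci $H_{\widetilde X}^{[1]}$ and $H_{X'}^{[1]}$. Over these loci $\Psi$ preserves every summand $H^{[\gamma]}$. Moreover, $\varsigma$ and $\Psi|_{H^{[1]}}$ agree there with the $\Gamma$-invariant parts of the corresponding maps for the cover.*

*Proof.* Pull the torsor back to a twisted curve of genus zero. If its monodromy is trivial at all but two marked points, the two remaining conjugacy classes are inverse to each other. So $M_Y(\tau)$ preserves each $H_Y^{[\gamma]}$ when $\tau\in H_Y^{[1]}$.

If the monodromy is trivial at all marked points, then the torsor is trivial, because the dual graph is a tree. The moduli stack of maps to $\widehat Y$ is thus a $\Gamma$-torsor over this part of the moduli stack of maps to $Y$, compatibly with obstruction theories. Correlators and pairings are both multiplied by $|\Gamma|$. Hence $M_Y(\tau)=M_{\widehat Y}(\tau)$ on $H_Y^{[1]}$; compare [CKK, §4.2].

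Apply this to $W$ and its fixed loci, with $\theta\in V^{[1]}$. The transforms $\mathcal F$ commute with pullback. The data $\sigma_{\widehat F}$ and $P_{\widehat F}1$ are $\Gamma$-invariant, so they descend to a factorization of $\mathcal F(M_W1|_F)$. By Step 3 of Proposition 4.1, $\sigma_F=\sigma_{\widehat F}\in H_F^{[1]}$.

It follows that $P_F$ preserves the summands and agrees with $P_{\widehat F}$ on $H^{[1]}$. Since $V^{[1]}$ is the $\Gamma$-invariant part of the space $V$ for the cover, the theorem follows from Section 5.3. ∎

### 6.2. The analytic form

Let $\Bbbk$ be the field of Puiseux series in $\mathbf y$ over $\overline{\mathbb Q}$. The A-model F-bundle of $Y$ is its quantum connection over a $\Bbbk$-analytic base $B_Y$ [KKPY, CKK]. On $B_Y$ the Novikov variables have ample valuation, the unit coordinate is free, and the remaining even coordinates have absolute value $<1$.

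Multiplying each variable of degree $e$, including $z$, by $b^{se}$ with $b\in\Bbbk^\times$ preserves the connection, up to the grading operator. So the F-bundle extends to the union of these translates of $B_Y$. We denote this union again by $B_Y$. This changes neither the atoms nor their invariants. It accommodates the constant term of $\varsigma$, which involves negative powers of $q$ already for varieties.

**Proposition 6.2.** *The maps $\varsigma$ and $\Psi$ define a $\mathsf{Hod}$-equivariant isomorphism of F-bundles over open polydiscs in $B_{\widetilde X}$ and $B_{X'}$, centered at $\mathsf{Hod}$-fixed points.*

*Proof.* Fix $0<|q|<1$, and put $Q^d=\mathbf y^{A\,\omega\cdot d}$ with $A\gg0$. By homogeneity, the coefficient of a monomial in $Q,t,z$ is an algebraic number times $q^e$, where $e$ is affine-linear in the exponents. Nonzero algebraic numbers have absolute value one. So all the series, and $\Psi^{-1}$, converge for small $t$ and $z$.

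The substitutions (2.2) have ample valuation, and $\tau^\circ+t$ lies in $B_{\widetilde X}$. A fixed rescaling moves the constant terms of $\varsigma$ of degree $>1$ into the unit polydisc. The other non-unit coordinates remain small if $A$ is large and $t$ is small. So $\varsigma(t)\in B_{X'}$.

By the divisor equation, small polydiscs in $H_{\widetilde X}$ and $H_{X'}$ are open subsets of these bases. The inverse function theorem finishes the proof. ∎

**Corollary 6.3.** *The three conjectures of [CKK, §4.3] and the conjecture of [CKK, §4.6] hold. So do their analogues for projectivizations of equivariant vector bundles.*

*Proof.* Let $X$ be a $G$-variety. The first conjecture is Proposition 6.2 for $[X/G]$, with all weights equal to one. The second is Theorem 6.1 for the torsor $X\to[X/G]$.

By the same theorem, the third conjecture reduces to comparing our maps with Iritani's for the variety $X$. His maps are characterized by (5.1), for the same space $W$ and the same Fourier integrals [I3, §§4–5]. His discrete transforms for $X$ and $\widetilde X$ are given by (4.5), multiplied by $e^{x_F/z}$. Since $V^+$ is arbitrary, the two constructions agree. Here we choose matching branches, and absorb his constant $H^2$-shift on $Z$ into (2.2).

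The fourth conjecture concerns subgroups $H_1<H_1'<H_2'<H_2$ with $H_1\triangleleft H_2$ and $H_1'\triangleleft H_2'$. Apply Theorem 6.1 to the $H_1'/H_1$-torsor $[X/H_1]\to[X/H_1']$. Then restrict to fixed loci, using Theorem 2.2(3). ∎

### 6.3. Cohomology of fixed loci

Let $X$ be a smooth projective variety with an action of $G$, and let $g\in G$ have centralizer $C(g)$. A general point of $B_X^{G\times\mathsf{Hod}}$ is an untwisted point of $B_{[X/\langle g\rangle]}$. There the sector $H^*(X^g)$ is a module over the untwisted quantum ring. So it splits into generalized eigenspaces $\mathsf H_{\alpha,g}$ of $\mathsf{Eu}\star$, indexed by the local $G$-equivariant atoms $\alpha$ of $X$ [CKK, §4.4].

**Corollary 6.4.** *The $C(g)\times\mathsf{Hod}$-module $\mathsf H_{\alpha,g}$ depends only on the $G$-equivariant atom represented by $\alpha$.*

*Suppose that $X$ is linearizable of dimension $n\ge3$. Let $L$ be an irreducible $\mathsf{Hod}$-module with a nonzero part of type $p-q\ge n-2$. Then the multiplicity of $L$ in $H^*(X^g)$ is at most its multiplicity in $H^*(X)$.*

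*Proof.* Equivalence of atoms is generated by disjoint unions, blowups and projective bundles. Choose $\omega$ to be $G$-invariant. By Theorems 2.2 and 6.1 for $[X/\langle g\rangle]$, the map $\Psi|_{z=0}$ preserves the $g$-sector and commutes with $\mathsf{Eu}\star$, $C(g)$ and $\mathsf{Hod}$. This proves the first claim.

A projective space with a linear action has only the atom of a point. By equivariant weak factorization [AKMW], every atom of a linearizable $X$ therefore comes from a $G$-variety $Y$ of dimension at most $n-2$.

In $H^*(Y^g)$, the module $L$ occurs only on the union $Y_0$ of the components of $Y$ that $g$ fixes pointwise. We have $[Y_0/\langle g\rangle]=Y_0\times B\langle g\rangle$, so $\mathsf{Eu}\star$ acts in the same way on its $g$-sector and on its untwisted sector. The inequality thus holds for each atom, and we sum over the atoms. ∎

## 7. Atoms of orbifolds and of their coarse spaces

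Define the local atoms of a stack $Y$ as for varieties. They are the components of the reduced spectral cover of $\mathsf{Eu}\star$ over the general locus of $B_Y^{\mathsf{Hod}}$, counted with their degrees. Identify local atoms along isomorphisms, disjoint unions and Proposition 6.2. Equivalent atoms are then joined by a chain of local isomorphisms of F-bundles, and they carry the same representation of $\mathsf{Hod}$.

Let $\mathbf a(Y)$ be the sum of the atoms of $Y$ in the free abelian group on equivalence classes. For blowups and bundles respectively,
$$\mathbf a(\widetilde X)=\mathbf a(X)+\nu\,\mathbf a(Z),\qquad\mathbf a(\widetilde X)=\nu\,\mathbf a(Z). \tag{7.1}$$

We use the destackification theorem of Bergh and Rydh [BR, Theorem B]. For $Y$ with trivial generic stabilizer, it gives a sequence $Y_m\to\dots\to Y_0=Y$ of stacks with simple normal crossings boundaries, the first of which is empty. Each step is a root along a boundary divisor, or a blowup in a smooth center that has normal crossings with the boundary. The last stack $Y_m$ is an iterated root stack over its coarse space along the image of the boundary. This coarse space is a smooth projective variety, and that image has simple normal crossings.

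**Theorem 7.1.**

1. *Every atom of a stack is an atom of a smooth projective variety.*
2. *Let $Y$ be connected, of dimension $n$ and with trivial generic stabilizer. Let $\mathcal J$ be the subgroup generated by the atoms of stacks of dimension at most $n-2$. Then, in the notation of Theorem D,*
$$\mathbf a(Y)\equiv\mathbf a(\overline Y)+\sum_D(k_D-1)\,\mathbf a(\overline D)\pmod{\mathcal J}.$$

*Proof.* (1) A quotient stack carries a vector bundle $N$ on which the stabilizers act faithfully. Replacing $Y$ by $\mathbb P(N\oplus\mathcal O)$, we may assume that the generic stabilizer is trivial. By (7.1), every atom of $Y$ is an atom of $Y_m$. By (7.1) and induction on the number of roots, every atom of $Y_m$ belongs to its coarse space or to an intersection of boundary divisors in that space. These are smooth projective varieties.

(2) By weak factorization, $\mathbf a(\overline Y)$ and $\mathbf a(\overline D)$ are well defined modulo $\mathcal J$. The quotient by $\mathcal J$ is torsion-free. We claim that every boundary component $D$ of every $Y_i$ satisfies
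$$\mathbf a(D)\equiv k_D\,\mathbf a(\overline D). \tag{7.2}$$

A blowup, or a root along another divisor, changes $\mathbf a(D)$ only by an element of $\mathcal J$. A root of order $l$ along $D$ replaces $D$ by the projectivization of a line bundle of weight $l$, which multiplies both $\mathbf a(D)$ and $k_D$ by $l$. So (7.2) holds before a step if and only if it holds after it. It is trivial on the coarse space of $Y_m$. Hence it holds on $Y_m$, and then on each $Y_i$.

Now consider $\mathbf a(Y_i)-\sum_D(k_D-1)\mathbf a(\overline D)$ modulo $\mathcal J$.

- A root of order $l$ along $D$ adds $(l-1)\mathbf a(D)$ to the first term and $(l-1)k_D\mathbf a(\overline D)$ to the sum. These agree by (7.2).
- A blowup of codimension at least two does not change the first term. Its exceptional divisor $D$ has $\mathbf a(D)\in\mathcal J$ by (7.1), so $\mathbf a(\overline D)\in\mathcal J$ by (7.2).

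The expression is therefore the same for $Y$, for $Y_m$, and for the coarse space of $Y_m$. For the last of these it equals $\mathbf a(\overline Y)$. ∎

This gives the following criterion.

> If an orbifold of dimension $n\ge2$ has trivial stabilizers in codimension one and has an atom outside $\mathcal J$, then its coarse space is irrational.

**Corollary 7.2.** *Let $Y$ be a connected two-dimensional stack with trivial generic stabilizer. The big quantum product on $H_Y$ is generically semisimple if and only if $\overline Y$ is rational and $\overline D\cong\mathbb P^1$ whenever $k_D>1$.*

*Proof.* This section applies equally to atoms defined over the whole even part of $B_Y$. Generic semisimplicity then means that all atoms have rank one, because at a semisimple point the eigenvalues of $\mathsf{Eu}\star$ are local coordinates.

The quantum cohomology of $BG$ at the origin is the center of the group algebra. So for $n=2$ all atoms in $\mathcal J$ have rank one. By Theorem 7.1(2), $Y$ is semisimple if and only if $\overline Y$ and all $\overline D$ with $k_D>1$ are.

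Rational curves and rational surfaces have only atoms of points. Curves of positive genus and irrational ruled surfaces have odd cohomology, so they are not semisimple. Any other surface has a minimal model with nef canonical class. There $\mathsf{Eu}\star$ is a scalar plus an operator that raises degree, so the minimal model has a single atom, of rank at least three. ∎
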